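\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\ep{\varepsilon}
\def\emb{\mathrm{emb}}
\def\cD{\mathcal{D}}
\def\cR{\mathcal{R}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\re{\mathop{\mathrm{Re}}}
\def\im{\mathop{\mathrm{Im}}}

\begin{document}

\begin{center}
{\Large\bf Disappearance of the embedded eigenvalues of hyperbolic 3-manifolds with cusps under Dehn filling}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the eigenvalues embedded in the continuous spectrum $[1,+\infty[$ of the Laplacian on a hyperbolic $3$-manifold of finite volume. Rigidity forbids the deformations that destroy such eigenvalues on surfaces. We show that Dehn filling destroys them instead. Under a rank condition on the Eisenstein series, and for every $\Lambda$, the fillings of one cusp that have an eigenvalue in $[1,\Lambda]$ form a set of density zero. The condition holds for congruence manifolds over every imaginary quadratic field, although their embedded eigenvalues obey Weyl's law. We obtain one-cusped hyperbolic $3$-manifolds of bounded volume with no embedded eigenvalue below any given level. No assumption on multiplicities is made.
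\end{abstract}

\section{Introduction}

Let $M$ be a connected, oriented, complete hyperbolic $3$-manifold of finite volume $|M|$, with cusps $C_0,\dots,C_h$. The cusp $C_j$ is isometric to $(\R^2/\Z^2)\times\,]a_j,+\infty[$ with the metric
\begin{equation}\label{cusp}
ds^2=y^{-2}(|dw|^2+dy^2),\qquad w=x_1+\tau_jx_2,\quad \im\tau_j>0 .
\end{equation}
The essential spectrum of $-\Delta$ is $[1,+\infty[$. We write $N_\emb(\lambda,M)$ for the number of eigenvalues in $[1,\lambda]$, with multiplicity. The corresponding eigenfunctions are cusp forms: their mean over every cusp torus is zero.

The theorem of Morame and Truc \cite{Mo-Tr} gives in this setting
\begin{equation}\label{upper}
N_\emb(\lambda,M)\le\frac{|M|}{6\pi^2}\,\lambda^{3/2}+C_M\,\lambda\ln\lambda\qquad(\lambda\gg1).
\end{equation}
The leading term is attained by congruence manifolds \cite{Rez}. The work of Phillips and Sarnak \cite{Ph-Sa}, \cite{Sar} suggests that this is exceptional, and that embedded eigenvalues are scarce in the absence of arithmetic or symmetry. On surfaces one tests this by deforming the hyperbolic structure. In dimension three the structure is rigid, and we use Dehn filling as a substitute.

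Suppose that $h\ge1$. For coprime integers $(p,q)$, let $M(p,q)$ be obtained by replacing $C_0$ with a solid torus whose meridian is the class $(p,q)$. By Thurston's theorem \cite{Thu}, \cite{Ne-Za}, all but finitely many $M(p,q)$ are hyperbolic. They have $h$ cusps and volume less than $|M|$, and they converge geometrically to $M$ as $(p,q)\to\infty$. A set of pairs has \emph{density zero} if it contains $o(R^2)$ pairs with $|p|+|q|\le R$.

Let $E_j(s)$ be the Eisenstein series of the cusp $C_j$. It converges for $\re s>2$ and is meromorphic on $\C$, see \cite{El-Gr-Me}. For $j\ge1$ its expansion in the cusp $C_0$ is
\begin{equation}\label{eis}
E_j(s)=c_{j,0}(s)\,y^{2-s}+\sum_{k\in\Z^2\setminus0}c_{j,k}(s)\,yK_{s-1}(|\xi_k|y)\,e^{2\pi ik\cdot x},
\end{equation}
where $\xi_k\in\C$ is defined by $2\pi k\cdot x=\re(\bar\xi_kw)$. We use the following condition.
\begin{itemize}
\item[(H)] For every $k\neq0$, the $h\times3$ matrix $\big(c_{j,0}(s),\,c_{j,k}(s),\,c_{j,-k}(s)\big)_{1\le j\le h}$ has rank $3$ for some $s$ with $\re s>2$.
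\end{itemize}

\begin{theorem}\label{ThA}
Let $h\ge1$ and $\Lambda\ge1$. Assume either that {\rm(H)} holds or that $N_\emb(\Lambda,M)=0$. Then
\[
N_\emb\big(\Lambda,M(p,q)\big)=0
\]
for all coprime $(p,q)$ outside a set of density zero.
\end{theorem}

Under (H), a diagonal argument shows that the lowest embedded eigenvalue of $M(p,q)$, if there is one, tends to infinity as $(p,q)\to\infty$ outside a single set of density zero.

Some hypothesis is needed. Suppose that an involution of $M$ acts on each cusp torus by $x\mapsto-x$, as for the Whitehead link. It extends to every filling, and the odd functions have discrete spectrum on all these manifolds. In this case $c_{j,k}=c_{j,-k}$, so (H) fails. On the other hand, (H) does hold for manifolds with as many embedded eigenvalues as (\ref{upper}) allows.

\begin{theorem}\label{ThB}
Let $\cO$ be the ring of integers of an imaginary quadratic field, and let $\pi_1,\pi_2$ be non-associate prime elements of norm greater than $9$. Let $\Gamma$ be the image in $PSL_2(\C)$ of
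\[
\Big\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in SL_2(\cO)\ ;\ a\equiv d\equiv1,\ c\equiv0\ \ ({\rm mod}\ \pi_1\pi_2)\Big\}.
\]
Then $M=\Gamma\backslash\mathbb H^3$ is a manifold, and it satisfies {\rm(H)} with $C_0$ the cusp at $\infty$.
\end{theorem}

Thus one sufficiently general filling of a single cusp removes all the embedded eigenvalues of these arithmetic manifolds up to any prescribed level.

\begin{theorem}\label{ThC}
There is a constant $V$ with the following property. For every $\Lambda$ there are infinitely many hyperbolic $3$-manifolds with exactly one cusp and volume less than $V$ that have no eigenvalue in $[1,\Lambda]$.
\end{theorem}

The manifolds depend on $\Lambda$. We do not obtain a single manifold without any embedded eigenvalue.

The closest earlier results concern dimension two, or metrics of variable curvature. Colin de Verdi\`ere \cite{Col} showed that a generic compactly supported perturbation of the metric of a surface removes all embedded eigenvalues. For hyperbolic surfaces, Wolpert \cite{Wol}, Judge \cite{Jud} and Luo \cite{Luo} proved that cusp forms disappear, assuming bounds on multiplicities that are still unproved. Judge's degeneration of a cone point to a cusp is the two-dimensional analogue of Dehn filling. Hillairet and Judge \cite{Hi-Ju} proved unconditionally that a generic hyperbolic triangle with one cusp has no nonconstant Neumann eigenfunction. In dimension three, Chavel and Dodziuk \cite{Ch-Do} described how the eigenvalues of closed fillings accumulate on $[1,+\infty[$. We know of no earlier result on the absence of embedded eigenvalues for hyperbolic $3$-manifolds of finite volume.

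To prove Theorem \ref{ThA} we cut off the ends, in the spirit of \cite{Col}. The solid torus then becomes one boundary coefficient $n_k$ for each Fourier mode $k$. If many fillings had an embedded eigenvalue, an overdetermined boundary problem would be solvable to all orders in the filling parameter. The expansion of $n_k$ contains Stirling's series, so it diverges, and its Borel transform has singularities whose position determines $\pm k$. Together with (H), this makes $n_k$ transcendental over the rest of the problem. Hence it can be replaced by any number without losing solvability. Replacing enough coefficients by non-real numbers gives a contradiction.

The algebra of Borel transforms that we use is \'Ecalle's, see \cite{Eca}, \cite{Mi-Sa}. The principle that divergence forces algebraic independence is familiar from Ramis's work in differential Galois theory. Theorem \ref{ThB} follows from the Fourier expansion of Eisenstein series with characters, and Theorem \ref{ThC} from repeated filling.

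\section{Proofs}

Fix $\Lambda$. We write $\lambda=1-\nu^2$ and fix $\nu_0=i\theta_0$ with $0\le\theta_0\le\sqrt{\Lambda-1}$. The parameter $\nu$ ranges over a small disc $\cD$ centred at $\nu_0$, which we shrink when necessary. The positive constants $c,C$ do not depend on the Fourier mode.

\subsection{Diagonalization of the Laplacian in the ends}

We recall the following facts from \cite{Thu} and \cite{Ne-Za}. The holonomy of $M$ lies in a holomorphic family $\rho_u$, where $u\in\C$ is small. For $j\ge1$, the two generators of $\pi_1(C_j)$ act, after a conjugation, by the translations by $1$ and $\tau_j(u)$. Those of $\pi_1(C_0)$ act, after a conjugation, by
\[
z\mapsto e^uz+\frac{e^u-1}u,\qquad z\mapsto e^{u\tau_0(u)}z+\frac{e^{u\tau_0(u)}-1}u .
\]
The conjugations and the $\tau_j(u)$ are holomorphic in $u$, and $\tau_j(0)=\tau_j$. The holonomy of $M(p,q)$ is $\rho_u$, where $u$ is the small solution of
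\begin{equation}\label{fill}
(p+q\,\tau_0(u))\,u=2\pi i .
\end{equation}

Put $\ep=|u|$ and $w=x_1+\tau_0(u)x_2$. Epstein's map \cite{Eps} into the upper half-space,
\[
(w,y)\mapsto\Big(\frac{e^{uw}-1}u-\frac{2\bar uy^2e^{uw}}{4+\ep^2y^2}\,,\ \frac{4y\,|e^{uw}|}{4+\ep^2y^2}\Big),
\]
is equivariant for this action of $\pi_1(C_0)$ and is real-analytic in $u$. It pulls the hyperbolic metric back to
\begin{equation}\label{tube}
y^{-2}\big(dy^2+|dw+\tfrac14\bar u^2y^2\,d\bar w|^2\big),\qquad 0<y<2/\ep .
\end{equation}
For $u=0$ this is (\ref{cusp}). For $u\ne0$, set $e^{-r}=\ep y/2$ and $uw=\ell+i\alpha$. Then (\ref{tube}) becomes $dr^2+\cosh^2r\,d\ell^2+\sinh^2r\,d\alpha^2$, the metric around a geodesic.

Fix a large $Y$. Let $X$ be the compact manifold obtained by removing $\{y>Y\}$ from each cusp, and let $T_0,\dots,T_h$ be its boundary tori. There are hyperbolic metrics $g_u$ on $X$, real-analytic in $u$ and with holonomy $\rho_u$, which equal (\ref{tube}) near $T_0$ and equal (\ref{cusp}) with $\tau_j(u)$ near $T_j$, $j\geq1$.

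To construct them, use normalized convex combinations in the hyperboloid model. Let ${\rm dev}$ be the developing map of $M$, and let $\sum_\gamma\chi(\gamma^{-1}P)=1$ be a partition of unity on the universal cover of $X$. The combination $\sum_\gamma\chi(\gamma^{-1}P)\rho_u(\gamma)\,{\rm dev}(\gamma^{-1}P)$ is $\rho_u$-equivariant. Near the boundary, join it to the model maps with a cut-off function. The result is ${\rm dev}$ for $u=0$, so it is an immersion for small $u$, and it defines $g_u$. When (\ref{fill}) holds, $M(p,q)$ is the union of $(X,g_u)$, of $h$ cusps, and of the solid torus $Y\le y\le2/\ep$.

Define $\xi_k=\xi_k(u)$ by $2\pi k\cdot x=\re(\bar\xi_kw)$. For the metric (\ref{tube}), the function $f(y)e^{2\pi ik\cdot x}$ is an eigenfunction with eigenvalue $\lambda$ if and only if
\begin{equation}\label{ode}
-\frac ym\Big(\frac my\,f'\Big)'+\Big(W_k-\frac\lambda{y^2}\Big)f=0,
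\end{equation}
where
\[
m=1-\frac{\ep^4y^4}{16},\qquad W_k=m^{-2}\,\big|\xi_k-\tfrac14\bar u^2y^2\bar\xi_k\big|^2 .
\]
Put $\kappa=\xi_k/\bar u$, so that $2\pi k\cdot x=\ell\re\kappa+\alpha\im\kappa$, and put $\mu_\pm=\frac12(|\im\kappa|\pm i\re\kappa)$. The \emph{regular} solution, the one bounded at $r=0$, is
\[
(\tanh r)^{|\im\kappa|}(\cosh r)^{-1-\nu}\,{}_2F_1\Big(\frac{1+\nu}2+\mu_+,\frac{1+\nu}2+\mu_-;1+|\im\kappa|;\tanh^2r\Big).
\]
Let $f_\pm=y^{1\pm\nu}(1+O(y^2))$ be the Frobenius solutions of (\ref{ode}) at $y=0$. They are analytic in $(u,\nu)$, including at $u=0$. By Gauss's connection formula, the regular solution is proportional to
\begin{equation}\label{gauss}
\frac{\Gamma(-\nu)\,\ep^{\nu}}{G(-\nu)}\,f_++\frac{\Gamma(\nu)\,\ep^{-\nu}}{G(\nu)}\,f_-,\qquad G(\nu)=\prod_\pm\Gamma\Big(\frac{1+\nu}2+\mu_\pm\Big).
\end{equation}
With $f$ the regular solution, we set
\begin{equation}\label{dtn}
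n_k(u,\nu)=n_{0,k}(u,\nu)=-\im\tau_0(u)\,\frac{m(Y)f'(Y)}{Yf(Y)} .
\end{equation}
For $j\ge1$ and $k\ne0$ we define $n_{j,k}$ in the same way, using $\tau_j(u)$, $m=1$ and the decaying Bessel solution in $C_j$. For $u=0$ we also use the decaying solution in $C_0$. All these coefficients are even in $k$.

We choose $Y$ so large that $(\Lambda+1)/Y^2\le|\xi_k(0)|^2/10$ for all $k\ne0$, and likewise in the other cusps. Write $u=u_1+iu_2$.

\begin{lemma}\label{unif}
Let $k\ne0$.

(a) For $j\ge1$, $n_{j,k}$ is holomorphic and bounded by $C|k|$ for $\nu\in\cD$ and $(u_1,u_2)$ in a neighbourhood of $0$ in $\C^2$ that does not depend on $k$.

(b) There are homogeneous polynomials $n_k^{(l)}$ of degree $l$ in $(u_1,u_2)$, holomorphic in $\nu\in\cD$, such that
\[
|n_k^{(l)}|\le C|k|\big(C^l+l!\,(C/|k|)^l\big)\ep^l,\qquad\Big|n_k-\sum_{l<l_0}n_k^{(l)}\Big|\le C_{l_0}|k|\,\ep^{l_0}.
\]
\end{lemma}

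\noindent{\bf Proof of Lemma \ref{unif}.}
Equation (\ref{ode}) is associated with the bilinear form
\[
a(f,g)=\int_{y>Y}\big(f'g'+(W_k-\lambda y^{-2})fg\big)\,m\,\frac{dy}y ,
\]
and $n_k=\im\tau_0(u)\,a(f,f)$ when the regular solution is normalized by $f(Y)=1$. Since $W_k\ge|\xi_k|^2/4$, our choice of $Y$ gives
\[
\re a(f,\bar f)\ge c\|f\|_k^2,\qquad\|f\|_k^2=\int_{y>Y}(|f'|^2+|k|^2|f|^2)\,|m|\,\frac{dy}y .
\]
In particular the regular solution does not vanish at $Y$.

The same inequality holds on $[Y,L]$ when $(u_1,u_2)\in\C^2$ has norm at most $c/L$. For $L\ge4Y$, the Lax--Milgram lemma then gives a solution $f_L$ with $f_L(Y)=1$ and $f_L(L)=0$. The coefficient $n_k^L$ defined from $f_L$ by (\ref{dtn}) is holomorphic in this complex ball, and it is bounded by $C|k|$. In the cusps $C_j$, $j\ge1$, the same argument works with $L=\infty$ on a fixed ball. This proves (a).

Coercivity survives conjugation by $e^{c|k|y}$ when $c$ is small. Hence $\|e^{c|k|(y-Y)}f\|_k^2\le C|k|$, both for $f=f_L$ and for the normalized regular solution. Cut off $f_{2L}$, or the regular solution, between $L/2$ and $L$, and compare it with $f_L$. This gives
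\[
|n_k^{2L}-n_k^L|\le C|k|e^{-c|k|L},\qquad|n_k-n_k^L|\le C|k|e^{-c|k|L}.
\]
The first bound holds on the complex ball of radius $c/L$, and the second at its real points.

By Cauchy's inequalities, the term of degree $l$ of $n_k^{2L}-n_k^L$ is at most $C|k|e^{-c|k|L}(CL\ep)^l$. Let $n_k^{(l)}$ be the limit of the terms of degree $l$ of $n_k^L$, as $L=2^i\cdot4Y\to\infty$. Summing over these $L$ and using $x^le^{-x}\le l!$, we get the first estimate in (b). For the second, replace $n_k$ by $n_k^L$ with $L$ a small multiple of $1/\ep$, and sum the Taylor remainders of the successive differences. $\square$

\medskip
For a fixed mode we can identify the divergent part of the expansion. Put
\begin{equation}\label{borel}
b_\nu(z)=\frac1z-\frac{\sinh(\nu z/2)}{\nu z\sinh(z/2)},\qquad S_\nu(\mu)=\sum_{l\ge1}b_\nu^{(l-1)}(0)\,\mu^{-l}.
\end{equation}
The function $b_\nu$ is odd and meromorphic. Its poles are simple and lie in $2\pi i\Z\setminus0$. Its residue at $\pm2\pi i$ is $\sin(\pi\nu)/(\pi\nu)$, which does not vanish on $\cD$.

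\begin{lemma}\label{stir}
For each $k\ne0$ we have $n_k=\Phi_k(u_1,u_2,\nu,\Psi_k)$, where $\Phi_k$ is holomorphic near $\{0\}\times\overline\cD\times\{0\}$, the derivative $\partial_\Psi\Phi_k$ does not vanish there, and $\Psi_k$ has the asymptotic expansion
\[
\Psi_k\sim S_\nu(i\kappa/2)+S_\nu(i\bar\kappa/2)\qquad(u\to0).
\]
\end{lemma}

\noindent{\bf Proof of Lemma \ref{stir}.}
Put $g_\pm=\Gamma(\mp\nu)(|\xi_k|/2)^{\pm\nu}f_\pm$ and
\[
\Psi_k=\sum_\pm\Big(\int_{-1/2}^{1/2}\frac{\Gamma'}\Gamma\big(\tfrac12+\mu_\pm+\sigma\nu\big)\,d\sigma-\ln\mu_\pm\Big).
\]
Then $e^{\nu\Psi_k}=(2/|\kappa|)^{2\nu}G(\nu)/G(-\nu)$. So (\ref{gauss}) is proportional to
\[
(g_++g_-)+\frac{e^{\nu\Psi_k}-1}\nu\cdot\nu g_+ .
\]
The solutions $g_++g_-$ and $\nu g_+$ are analytic in $(u,\nu)$, even at $\nu=0$. Their Wronskian is a nonzero multiple of $\pi\nu/\sin\pi\nu$. For $u=0$ the first one is $2yK_\nu(|\xi_k|y)$, which does not vanish at $Y$. Substitution in (\ref{dtn}) gives $\Phi_k$ with the stated properties.

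For large real $\mu$, the standard integral for $\Gamma'/\Gamma$ gives
\[
\int_{-1/2}^{1/2}\frac{\Gamma'}\Gamma\big(\tfrac12+\mu+\sigma\nu\big)\,d\sigma-\ln\mu=\int_0^\infty b_\nu(z)e^{-\mu z}dz\sim S_\nu(\mu).
\]
By Stirling's formula the expansion is uniform in $\re\mu\ge0$. Finally, $S_\nu$ is even and $\{\mu_+^2,\mu_-^2\}=\{(i\kappa/2)^2,(i\bar\kappa/2)^2\}$. $\square$

\subsection{Reduction to a finite matrix}\label{red}

For $f\in H=H^1(X)$, let $f_{j,k}$ be the Fourier coefficients of its trace on $T_j$, and put $f_k=f_{0,k}$. Let $J\subset\Z^2$ be a finite symmetric set containing $0$. Define
\[
Q_J(f,g)=\int_X\big(\langle df,dg\rangle_{g_u}-\lambda fg\big)\,dv_{g_u}+\sum_{j=1}^h\sum_{k\ne0}n_{j,k}f_{j,k}\,g_{j,-k}+\sum_{k\notin J}n_kf_kg_{-k}.
\]
By Lemma \ref{unif} this is a bounded bilinear form on $H$, and it has an asymptotic expansion in $u$, in norm. For $t=(t_k)\in\C^J$ with $t_k=t_{-k}$, let $\cP(J,t)$ be the following problem for $f\in H$:
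\begin{equation}\label{prob}
f_{j,0}=0\quad(1\le j\le h),\qquad Q_J(f,g)+\sum_{k\in J}t_kf_kg_{-k}=0\quad\text{for all }g\in H .
\end{equation}
To \emph{release} a symmetric set $I\subset J$ means to keep only the test functions with $g_k=0$ for $k\in I$. The released problem does not involve the $t_k$ with $k\in I$.

Let $f$ be an eigenfunction of $M(p,q)$ with $\lambda\ge1$. Its constant terms in the cusps vanish, its other modes in the cusps decay, and its modes in the solid torus are regular. By Green's formula, $f|_X$ is a nonzero solution of $\cP(\{0\},t)$ with $t=n_0(u,\nu)$, provided that this number is finite. In all cases it solves the problem with the mode $0$ released.

The form $Q_J(0,\nu_0)$ is coercive up to a compact term. So it is coercive on a closed subspace $H'$ of finite codimension. We may assume that $H'$ is stable under conjugation, and that the functionals $f_{j,0}$ and $f_k$, $k\in J$, vanish on it. For $(u,\nu)$ near $(0,\nu_0)$, the equations with $g\in H'$ determine the component of $f$ in $H'$ from its component in a complement.

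In this way (\ref{prob}) becomes a finite linear system. Its matrix is affine in $t$, and its entries are holomorphic functions of the form $Q_J$. There is a nonzero solution if and only if all the maximal minors vanish. The same holds for the released problems. It also holds when $u$, $\nu$, $t$ and $f$ are formal series and $Q_J$ is replaced by its expansion.

\begin{lemma}\label{inj}
Let $I=\{0\}$, or assume {\rm(H)} and let $I=\{0,\pm k\}$. For $u=0$ and for $\nu$ in a dense subset of $\cD$, the problem $\cP(I,t)$ with $I$ released has only the zero solution.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{inj}.}
Put $s=1+\nu$. The matrix $(c_{j,k'}(s))_{j\ge1,\,k'\in I}$ has rank $|I|$ outside a discrete set. This follows by meromorphic continuation from (H), or, when $I=\{0\}$, from $c_{1,0}(s)>0$ for real $s>2$. Take such an $s$ which is not a pole of any $E_j$ and for which $\lambda$ is not real.

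A solution extends, mode by mode, to an eigenfunction $f$ on $M$. It decays in $C_1,\dots,C_h$. In $C_0$ it equals
\[
Ay^s+By^{2-s}+\sum_\pm A_\pm\,yI_\nu(|\xi_k|y)\,e^{\pm2\pi ik\cdot x}
\]
plus decaying modes, with $A_\pm=0$ if $I=\{0\}$. Green's formula for $f$ and $E_j(s)$ gives
\[
2\nu A\,c_{j,0}+A_+c_{j,-k}+A_-c_{j,k}=0\qquad(1\le j\le h).
\]
Hence $A=A_\pm=0$. Green's formula for $f$ and $E_0(s)$ then gives $B=0$. So $f\in L^2(M)$, and $f=0$ because $\lambda$ is not real. $\square$

\subsection{Absence of formal eigenvalue branches}

In this subsection $\ep$ is a formal variable. The Borel transform of a series $f=\sum_{l\ge0}f_l\,\ep^l$ is
\[
\hat f(\zeta)=\sum_{l\ge1}f_l\,\frac{\zeta^{l-1}}{(l-1)!}.
\]
Let $\omega\in\C\setminus0$ and let $E$ be a Banach space. We denote by $\cR_\omega(E)$ the space of series with coefficients in $E$ whose Borel transform converges near $0$ and extends holomorphically to a neighbourhood of the closed segment $[0,\omega]$. It contains all convergent series. Put
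\[
\cR_\omega=\cR_\omega(\C),\qquad\tilde\cR_\omega(E)=\bigcup_{N\ge1}\ \sum_{r=0}^{N-1}\ep^{r/N}\cR_\omega(E),\qquad\cK_\omega=\tilde\cR_\omega(\C)[\ep^{-1}].
\]
The next lemma collects standard facts, see \cite{Mi-Sa}. We include the short proofs.

\begin{lemma}\label{ring}
(a) Let $f\in\cR_\omega(E)$, and let $\Phi$ be a holomorphic map from a neighbourhood of $f(0)$ to a Banach space $E'$. Then $\Phi(f)\in\cR_\omega(E')$. The same holds with $\tilde\cR_\omega$ in place of $\cR_\omega$.

(b) If $\eta=\ep+O(\ep^2)$ is convergent, then $f\in\cR_\omega(E)$ if and only if $f\circ\eta\in\cR_\omega(E)$.

(c) $\cK_\omega$ is an algebraically closed field. Its elements without negative powers of $\ep$ belong to $\tilde\cR_\omega(\C)$, and $\cK_\omega\cap\C[[\ep]]=\cR_\omega$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{ring}.}
(a) Choose a convex neighbourhood of $[0,\omega]$ on which $\hat f$ is bounded. The Borel transform turns products into convolutions along the segment $[0,\zeta]$. So the term of degree $l$ in the Taylor series of $\Phi$ at $f(0)$ contributes at most $C^l|\zeta|^{l-1}/(l-1)!$, and the sum converges uniformly.

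If $f=\sum_r\delta^rf_r(\ep)$ with $\delta=\ep^{1/N}$, group the powers of $\delta$ modulo $N$. This writes $\Phi(\sum_r\delta^rx_r)$ as $\sum_r\delta^r\Phi_r(\delta^N,x)$ with $\Phi_r$ holomorphic, and the first case applies.

(b) Write $1/\eta=1/\ep+\gamma(\ep)$, with $\gamma$ convergent, and $\partial=d/d(1/\ep)$. Then $f\circ\eta=\sum_l\gamma^l\partial^lf/l!$. For $l\geq1$ the Borel transform of $\partial^lf$ is $(-\zeta)^l\hat f$, so the sum converges as in (a). The inverse of $\eta$ is of the same form as $\eta$.

(c) Division by $\ep$ differentiates the Borel transform, so it preserves $\cR_\omega$ on series without constant term. By (a), series with nonzero constant term are invertible in $\cR_\omega$. Hensel's lemma also holds by (a), because a coprime factorization of a monic polynomial depends holomorphically on its coefficients. Thus $\cR_\omega$ is a Henselian discrete valuation ring with residue field $\C$. Every finite extension of its fraction field is totally and tamely ramified, hence generated by a root of $\ep$ \cite[II.7]{Neu}. The assertions follow. $\square$

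\medskip
We now restrict all the expansions to a ray $u=\ep e^{i\varphi}$. Put $\omega_k=\pi\xi_k(0)e^{i\varphi}$. We choose $\varphi$ outside a countable set, so that
\begin{equation}\label{gen}
\bar\omega_{k'}\notin\R\,\omega_k\qquad\text{for all }k,k'\ne0 .
\end{equation}
The ray need not contain any actual filling. Until the end of this subsection, $n_k$, $\Psi_k$ and $Q_J$ denote formal series in $\ep$. Their coefficients are bounded holomorphic functions of $\nu\in\cD$, and we omit the corresponding Banach spaces from the notation.

\begin{lemma}\label{div}
Let $k\ne0$ and $\omega=\omega_k$.

(a) If $J$ contains all $k'\in\R k\cap\Z^2$ with $|k'|\le|k|$, then $Q_J\in\cR_\omega$.

(b) If $\nu(\ep)\in\cK_\omega$ and $\nu(0)=\nu_0$, then $n_k(\ep,\nu(\ep))\notin\cK_\omega$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{div}.}
(a) The first two terms of $Q_J$ are convergent series. By Lemma \ref{unif}, the part of the third term with $|k'|\ge K$ has a Borel transform that converges in norm for $|\zeta|<K/C$. We take $K>C|\omega|$. Finitely many modes $k'\notin J$ remain.

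For such a mode put $\eta=\ep\,\xi_{k'}(0)/\xi_{k'}(\ep e^{i\varphi})$, so that $i\kappa/2=i\omega_{k'}/(2\pi\eta)$. As a series in $\eta$, $S_\nu(i\kappa/2)$ has the Borel transform
\begin{equation}\label{pole}
\frac{2\pi}{i\omega_{k'}}\,b_\nu\Big(\frac{2\pi\zeta}{i\omega_{k'}}\Big).
\end{equation}
Its poles are nonzero integer multiples of $\omega_{k'}$. None of them lies on $[0,\omega]$, since $k'\notin J$. Likewise $S_\nu(i\bar\kappa/2)$ gives poles at multiples of $\bar\omega_{k'}$, which avoid $[0,\omega]$ by (\ref{gen}). Lemma \ref{ring}(b) gives $\Psi_{k'}\in\cR_\omega$. Lemmas \ref{stir} and \ref{ring}(a) then give $n_{k'}\in\cR_\omega$.

(b) For $k'=k$, the only pole of (\ref{pole}) on $[0,\omega]$ is the simple pole at $\omega$. Let ${\bf e}$ be a series with Borel transform $1/(\zeta-\omega)$. Subtracting the pole, we obtain
\[
\Psi_k=\frac{\sin\pi\nu}{\pi\nu}\;{\bf e}\circ\eta+R(\ep,\nu),\qquad R\in\cR_\omega .
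\]
Evaluation at $\nu$ is a holomorphic map. So by Lemma \ref{ring}(a), both $R$ and the nonzero factor $\sin(\pi\nu)/(\pi\nu)$ belong to $\cK_\omega$ after we substitute $\nu(\ep)$.

Suppose that $n_k(\ep,\nu(\ep))\in\cK_\omega$. Inverting $\Phi_k$ in its last variable, we get $\Psi_k(\ep,\nu(\ep))\in\cK_\omega$. Hence ${\bf e}\circ\eta\in\cK_\omega\cap\C[[\ep]]=\cR_\omega$, and so ${\bf e}\in\cR_\omega$. This contradicts the pole of $\hat{\bf e}$ at $\omega$. $\square$

\begin{lemma}\label{nobranch}
Under the assumptions of Theorem \ref{ThA}, there is no series $\nu(\ep)\in\C[[\ep^{1/N}]]$ with $\nu(0)=\nu_0$ such that $\cP(\{0\},t)$ has a nonzero solution in $H[[\ep^{1/N}]]$ for every $t\in\C$.
\end{lemma}

\noindent{\bf Proof of Lemma \ref{nobranch}.}
Suppose that $\nu(\ep)$ exists. List the pairs $\pm k\ne0$ in order of non-decreasing $|\omega_k|$. Let $J_i$ consist of $0$ and the first $i$ pairs. Consider the statement
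\begin{itemize}
\item[$(A_i)$] for $\nu=\nu(\ep)$, the problem $\cP(J_i,t)$ has a nonzero formal solution for every constant $t$.
\end{itemize}
Our assumption is $(A_0)$. We show that, under (H), $(A_{i-1})$ implies $(A_i)$. Let $\pm k$ be the $i$-th pair and $\omega=\omega_k$. By Lemmas \ref{div}(a) and \ref{ring}(a), the finite matrices attached to $J_i$ in \S\ref{red} have entries in $\cR_\omega$.

\emph{First, $\nu(\ep)\in\cK_\omega$.} Let $I=\{0,\pm k\}$. Choose $\nu_1$ as in Lemma \ref{inj}, in the disc where the reduction is valid. For $k'\in J_i\setminus I$, take for $t_{k'}$ the constant $n_{k'}(0,\nu_1)$, and release $I$. This problem has only the zero solution at $(\ep,\nu)=(0,\nu_1)$. So one of its maximal minors $d(\ep,\nu)\in\cR_\omega$ satisfies $d(0,\cdot)\not\equiv0$. By $(A_{i-1})$ it has a nonzero formal solution at $\nu(\ep)$, so $d(\ep,\nu(\ep))=0$.

The coefficients of the Weierstrass polynomial of a function near $d(0,\cdot)$ depend holomorphically on that function, since the power sums of the zeros are contour integrals. By Lemma \ref{ring}(a), the Weierstrass polynomial of $d$ therefore has coefficients in $\cR_\omega$. It vanishes at $\nu(\ep)$, so Lemma \ref{ring}(c) gives $\nu(\ep)\in\cK_\omega$.

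\emph{Next, $(A_i)$ holds.} Fix arbitrary constants $t_{k'}$ for $k'\in J_{i-1}$. At $\nu=\nu(\ep)$, the maximal minors of $\cP(J_i,t)$ are polynomials in $t_k$ with coefficients in $\cK_\omega$. By $(A_{i-1})$ they vanish at $t_k=n_k(\ep,\nu(\ep))$. This series is transcendental over $\cK_\omega$, by Lemmas \ref{div}(b) and \ref{ring}(c). So the minors vanish identically in $t_k$, which is $(A_i)$.

\emph{Conclusion.} The cusp forms of $M$ with eigenvalue $1-\nu_0^2$ form a space of finite dimension. By analyticity, each is determined by its Fourier coefficients on $T_0$. So we can choose $i$ such that the coefficients with $k\in J_i$ already determine it. If $N_\emb(\Lambda,M)=0$ we take $i=0$, and (H) is not needed.

Apply $(A_i)$ with all $t_k=\sqrt{-1}$. The lowest coefficient of the formal solution is a nonzero solution $f\in H$ of (\ref{prob}) at $(0,\nu_0)$. The form $Q_{J_i}(0,\nu_0)$ is real on the pair $(f,\bar f)$. Taking $g=\bar f$ and the imaginary part, we get $f_k=0$ for all $k\in J_i$. Equation (\ref{prob}) then shows that the normal derivatives of these modes vanish as well. So $f$ extends to a cusp form on $M$ whose coefficients with $k\in J_i$ are zero. Hence $f=0$, a contradiction. $\square$

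\subsection{Proof of Theorem \ref{ThA}}

Call $(p,q)$ \emph{exceptional} if $M(p,q)$ has an eigenvalue $1-\nu^2$ with $\nu=i\theta\in\cD$ and $\theta\ge0$. We choose one such $\nu$ for each exceptional pair. By compactness of $[0,\sqrt{\Lambda-1}]$, it is enough to prove that the exceptional pairs have density zero when $\cD$ is small. Let $u=\ep e^{i\varphi}$ now be the solution of (\ref{fill}), and let $t=n_0(u,\nu)$.

\medskip
\emph{Step 1: the eigenvalue is close to $1-\nu_0^2$.} By Lemma \ref{inj}, the problem with the mode $0$ released has a maximal minor $d_*(u,\nu)$ with $d_*(0,\cdot)\not\equiv0$. Shrink $\cD$ so that $d_*(0,\cdot)$ has no zero in $\overline\cD\setminus\{\nu_0\}$. At an exceptional pair we have $d_*(u,\nu)=0$, so $d_*(0,\nu)=O(\ep)$. If $d_*(0,\nu_0)\ne0$, there are only finitely many such pairs. Otherwise
\begin{equation}\label{close}
\nu-\nu_0=O(\ep^c).
\end{equation}

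\emph{Step 2: elimination of $\nu$.} Let $d_1,\dots,d_l$ be the maximal minors of $\cP(\{0\},t)$. We regard them, and $d_*$, as elements of $\C[[u_1,u_2,\nu-\nu_0]][t]$. Let $W$ be the Weierstrass polynomial of $d_*$ in $\nu-\nu_0$, and let $r_i$ be the remainder of $d_i$ modulo $W$. With new variables $z_i$, consider the resultant
\[
{\rm Res}_\nu\Big(W,\sum_iz_ir_i\Big)\in\C[[u_1,u_2]][t,z_1,\dots,z_l].
\]
On a ray satisfying (\ref{gen}), it is the product of the polynomials $\sum_iz_i\,d_i(\ep,\nu(\ep),t)$ over the Puiseux roots $\nu(\ep)$ of $W$. By Lemma \ref{nobranch}, none of these factors is zero. So some monomial in $z$ has a nonzero coefficient $P\in\C[[u_1,u_2]][t]$ in the resultant. This coefficient lies in the ideal generated by $d_*,d_1,\dots,d_l$.

Consider exceptional pairs for which $t$ stays bounded. The actual minors vanish at these pairs. By Lemma \ref{unif} and (\ref{close}), the truncations of their formal series are $O(\ep^A)$ for any $A$, once the order of truncation is large enough. This property passes to the ideal that they generate, and hence to $P$. Let $P_0\ne0$ be the homogeneous part of $P$ of lowest degree in $(u_1,u_2)$. We obtain
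\begin{equation}\label{rel}
P_0(\cos\varphi,\sin\varphi,t)=O(\ep).
\end{equation}

\emph{Step 3: the value of $t$.} For $k=0$ we have $\mu_\pm=0$ and $f_\pm=y^{1\pm\nu}(1+O(\ep^4))$. Write the argument of $\Gamma(1+i\theta)/\Gamma(\frac{1+i\theta}2)^2$ as $\theta\beta(\theta)$, with $\beta$ smooth. By (\ref{gauss}), the regular solution is proportional to
\[
\frac y\theta\,\sin\Big(\theta\big(\ln\frac1{\ep y}+\beta(\theta)\big)\Big)+O\Big(\ep^4\ln\frac1\ep\Big),
\]
in the $C^1$ norm near $y=Y$. Put $a=Y^{-2}\im\tau_0$ and $L=\ln(1/(\ep Y))+\beta(\theta_0)$. By (\ref{fill}), up to errors that tend to $0$,
\begin{equation}\label{polar}
\varphi=\frac\pi2-\arg(p+q\tau_0),\qquad L=\ln|p+q\tau_0|+{\rm const}.
\end{equation}

Suppose first that $\theta_0>0$, and put $\vartheta=\theta_0L$ modulo $\pi$. When $\vartheta$ stays away from $0$, (\ref{dtn}) and (\ref{close}) give
\[
t=a(\theta_0\cot\vartheta-1)+o(1).
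\]
By (\ref{rel}), every limit point of $(\varphi,\vartheta)$ along exceptional pairs lies in the set
\[
\{\vartheta=0\}\cup\big\{P_0\big(\cos\varphi,\sin\varphi,a(\theta_0\cot\vartheta-1)\big)=0\big\}.
\]
This set is compact and has measure zero. Cover it by finitely many open rectangles of total area less than $\delta$. By (\ref{polar}) and a count of lattice points, at most $C\delta R^2+o(R^2)$ pairs with $|p|+|q|\le R$ fall in these rectangles. Since $\delta$ is arbitrary, the exceptional pairs have density zero.

Suppose now that $\theta_0=0$. Then $\theta=O(\ep^c)$, and (\ref{dtn}) gives
\[
t+a=a/L+O(\ep^{c'})\qquad\text{for some }c'>0 .
\]
Expand $P_0$ in powers of $t+a$, and let $P_1(u_1,u_2)$ be the first nonzero coefficient. Since $\ep$ is smaller than every power of $1/L$, (\ref{rel}) implies that $P_1(\cos\varphi,\sin\varphi)\to0$. So the exceptional pairs accumulate in finitely many directions only, and again they have density zero. $\square$

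\subsection{Proof of Theorem \ref{ThB}}

The primes $\pi_1,\pi_2$ do not divide $6$. An elliptic element of $SL_2(\cO)$ has trace $0$ or $\pm1$, which is not $2$ modulo $\pi_1\pi_2$. So $\Gamma$ is torsion-free. The group $\cO^\times$ embeds as a proper subgroup of each $(\cO/\pi_i)^\times$. In particular, the stabilizer of $\infty$ in $\Gamma$ is the group of translations by $\cO$. We index its characters by $k\in\cO$, writing $e_k(z)=\exp(2\pi i\,{\rm Tr}(kz/\mathfrak d))$, where $\mathfrak d$ generates the different.

Let $\chi_1,\chi_2$ be nontrivial characters of $(\cO/\pi_1)^\times$ and $(\cO/\pi_2)^\times$, extended by zero, that agree on $\cO^\times$. Such a pair exists with $\chi_2(-1)=1$, and another with $\chi_2(-1)=-1$. For $\re s>2$ put
\[
E(z,y)=\sum_{(c,d)\in\cO^2\setminus0}\chi_1(c)\,\bar\chi_2(d)\,\Big(\frac y{|\pi_2cz+d|^2+|\pi_2c|^2y^2}\Big)^s .
\]
The right action of $\Gamma$ on the rows $(\pi_2c,d)$ preserves $c$ modulo $\pi_1$ and $d$ modulo $\pi_2$. Grouping the rows into orbits, we see that $E$ is a linear combination of the $E_j(s)$. The orbits belonging to the cusp $\infty$ contain a row with $c=0$, where $\chi_1$ vanishes. So only the $E_j(s)$ with $j\ge1$ occur.

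Write $d=d_0+\pi_2l$ and apply Poisson's formula in $l\in\cO$. The dual variable $n\in\cO$ contributes $e_n(cz+d_0/\pi_2)$. The sum over $d_0$ is then $\chi_2(n)$ times a nonzero Gauss sum. Hence $E$ has no constant term at $\infty$. Its coefficient of index $k\ne0$ is, up to a nonzero factor depending only on $s$ and $|k|$,
\[
D(k,s)=\sum_{cn=k}\chi_1(c)\,\chi_2(n)\,|c|^{2-2s}.
\]
Let $\pi_2^v$ be the exact power of $\pi_2$ dividing $k$. The nonzero terms with smallest $|c|$ are those with $c\in\cO^\times\pi_2^v$. Their coefficients add up to $|\cO^\times|\,\chi_1(\pi_2)^v\chi_2(k/\pi_2^v)\ne0$. So $D(k,s)\ne0$ for large real $s$. Moreover $D(-k,s)=\chi_2(-1)D(k,s)$.

For large real $s$, the row space of the matrix in (H) therefore contains $(0,1,1)$ and $(0,1,-1)$. It also contains a row with first entry $c_{1,0}(s)>0$. So its rank is $3$. $\square$

\subsection{Proof of Theorem \ref{ThC}}

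Let $M$ be one of the manifolds of Theorem \ref{ThB}, and put $V=|M|$. By (H) it has at least four cusps. Coprime pairs have positive density, so Theorem \ref{ThA} gives a hyperbolic filling $M'$ of $M$ with $N_\emb(\Lambda,M')=0$.

As long as two cusps remain, the second case of Theorem \ref{ThA} allows us to fill one more cusp and keep this property. Each filling decreases the volume. At the last step there are infinitely many admissible pairs $(p,q)$. The volumes of the resulting one-cusped manifolds tend to the volume of the preceding manifold strictly from below, so infinitely many of these manifolds are distinct. $\square$

\end{document}
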